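\documentclass[11pt]{amsart}
\usepackage[a4paper,width=17cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{On the Boundary Behavior of Harmonic Functions along Green Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be an arbitrary domain in $\R^n$, $n\ge3$. The gradient lines of its Green function play the role that the normals play in a smooth domain. We prove that almost every Green line converges to a minimal point of the Martin boundary, and that the limit is distributed according to harmonic measure. This solves the Brelot--Choquet problem in space. It follows that every positive harmonic function converges in measure along the Green lines to the derivative of its boundary measure. Convergence almost everywhere fails: for each $n\ge3$ we construct a bounded domain and a bounded harmonic function which diverges along almost every Green line.
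\end{abstract}

\section{Introduction}

Let $G(x,y)$ be the Green function of a domain $\Omega\subset\R^n$, $n\ge3$, normalized by $-\Delta G(x,\cdot)=\delta_x$. Fix $o\in\Omega$ and write $G=G(o,\cdot)$. The Martin compactification $\widehat\Omega$ is the smallest compactification to which all the kernels $K(x,\cdot)=G(x,\cdot)/G$ extend continuously. A positive harmonic function $u$ can be written as
\[
u(x)=\int K(x,\zeta)\,d\mu_u(\zeta)
\]
with a unique measure $\mu_u$ on the minimal points of $\widehat\Omega\setminus\Omega$ (see \cite{AG}). We call $\mu_u$ the boundary measure of $u$. The measure $\mu_1$ is the harmonic measure of the Martin boundary.

\begin{definition}[\cite{BC}]
A \emph{Green line} is a maximal trajectory of $-\nabla G$ issuing from $o$. The \emph{Green measure} $g$ on the set of lines is the normalized area measure of their initial directions.
\end{definition}

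On almost every line $\ell$ the function $G$ takes all positive values, and $\ell(t)$ denotes the point where $G=t$. In a ball centered at $o$ the Green lines are the radii. In a smooth domain they reach the boundary along the normals.

Our aim is to relate the behavior of $u$ along these lines to $\mu_u$, with no assumption on the domain. The first question is whether a line determines a point of the boundary on which $\mu_u$ lives.

\begin{theorem}\label{A}
Let $\Omega$ be any domain in $\R^n$, $n\ge3$. For $g$-almost every line the limit $\zeta(\ell)=\lim_{t\to0}\ell(t)$ exists in $\widehat\Omega$ and is a minimal boundary point. The image of $g$ under $\zeta$ is $\mu_1$.
\end{theorem}

\begin{corollary}\label{C}
For every positive harmonic function $u$ in $\Omega$,
\[
u(\ell(t))\longrightarrow \frac{d\mu_u}{d\mu_1}(\zeta(\ell))\quad\text{in $g$-measure as }t\to0 .
\]
In particular, on almost every line along which $u$ has a limit, this limit is the derivative of the boundary measure.
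\end{corollary}

Fatou's theorem suggests that the convergence should hold almost everywhere. This is false.

\begin{theorem}\label{B}
For every $n\ge3$ there are a bounded domain $\Omega\subset\R^n$, a point $o\in\Omega$ and a bounded harmonic function $u$ in $\Omega$ such that, for $g$-almost every $\ell$, the limit $\lim_{t\to0}u(\ell(t))$ does not exist.
\end{theorem}

For a half-space, the relation between boundary limits and derivatives of the boundary measure was found by Loomis \cite{Lo}, Rudin \cite{R}, and Ramey and Ullrich \cite{RU}. Logunov \cite{Lg} carried it over to smooth domains, and pointed to the absence of conformal maps for $n\ge3$ as the obstacle to treating general ones. Green lines are the substitute for conformal images of radii that Brelot and Choquet introduced in 1951 \cite{BC}. They proved that almost every line has a Euclidean endpoint. Godefroid \cite{Go} showed that functions of finite energy have limits along almost all lines, and Maeda \cite{M} obtained convergence in the Kuramochi compactification; see also \cite{I,NS}. The question of convergence in the Martin compactification is known as the Brelot--Choquet problem. Hasumi \cite[Chapter VI]{H} answered it for Riemann surfaces of Parreau--Widom type. In space it is immediate when the Martin and Euclidean boundaries coincide, as they do for Lipschitz domains. We know of no earlier answer for general domains with $n\ge3$.

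Section \ref{S2} collects estimates for subharmonic functions along Green lines. Theorem \ref{A} is proved in Section \ref{S3} and Theorem \ref{B} in Section \ref{S4}. Corollary \ref{C} is derived in Section \ref{S5}.

Let us indicate why the two answers differ. The sets where $K(x,\cdot)$ is large and where it is small support subharmonic functions that vanish on the boundary. If the Riesz measures of two such functions are nearly proportional in a ball, then the two supports nearly fill the ball. This is the blow-up argument in the proof by Tolsa and Volberg \cite{TV} of Tsirelson's theorem on triple points \cite{T}. We make it summable over all scales with the help of Hellinger sums. A bounded harmonic function obeys no such constraint. Our example imitates a counter-current heat exchanger: the lines are raised through many small steps by reservoirs of harmonic measure, and the reservoirs are used again and again.

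\section{Estimates along Green lines}\label{S2}

We use two facts from \cite{BC}. Almost every line is defined for all $t>0$. The distribution of $\ell(t)$ is the harmonic measure of $\{G>t\}$ at $o$, which is $|\nabla G|\,dS$ on $\{G=t\}$. By the coarea formula,
\begin{equation}\label{flux}
\int\Big(\int_\ell\varphi\,ds\Big)dg=\int_\Omega\varphi\,|\nabla G|\,dx\qquad\text{for Borel }\varphi\ge0 .
\end{equation}
So almost every line has finite length in each bounded set, and has an endpoint $\xi\in\partial\Omega\cup\{\infty\}$. The distribution of $\xi$ is harmonic measure. We write $\omega^x$ for the harmonic measure at $x$ restricted to $\partial\Omega$, and $\omega=\omega^o$.

Suppose that $X$ is subharmonic and $0\le X\le CG$ outside a compact subset of $\Omega$. We extend $X$ by zero. After a correction on the polar set of irregular points, the extension is subharmonic across $\partial\Omega$. In particular $\Delta G=\omega$ away from $o$.

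Call a family of arcs \emph{sparse} if there is a Borel function $\varphi\ge0$ with $\int\varphi|\nabla G|<\infty$ such that $\int_\gamma\varphi\,ds\ge1$ for each arc $\gamma$ of the family. By \eqref{flux}, almost every line contains only finitely many non-overlapping arcs of a sparse family.

Let $\overline X(y,r)$ be the mean of $X$ over $\partial B(y,r)$, and put
\[
F_X(y,r)=\frac1r\int_{B(y,2r)}|\nabla X| .
\]

\begin{lemma}\label{sub}
Let $X\ge0$ be subharmonic near $\overline B(y,4r)$.
\begin{enumerate}[(i)]
\item We have $\overline X(y,r)-X(y)=c_n\int_0^r\Delta X(B(y,s))s^{1-n}ds$, and
\[
\sup_{\overline B(y,r/2)}X+r^{2-n}\Delta X(B(y,r/2))\le C\overline X(y,r).
\]
\item We have $\Delta X(B(y,r))\le CF_X(y,r)$, and
\[
r^{2-n}F_X(y,r)+\int_0^rF_X(y,s)s^{1-n}ds\le C\overline X(y,4r).
\]
\item There is $\e_n>0$ with the following property. If $X\le\e_n\overline X(y,r)$ on a set $E\subset B(y,r/2)$ with $|E|\ge\kappa r^n$, then $\overline X(y,r)\le C\kappa^{-1}r^{2-n}\Delta X(B(y,r))$.
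\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is classical. The first inequality in (ii) follows by testing with a cutoff function. The second follows from
\[
\int_{B(y,2r)}|\nabla X(z)|\,|z-y|^{1-n}dz\le C\overline X(y,4r).
\]
To prove this, write $X=H-p$ in $B(y,4r)$, with $H$ harmonic and $p$ a Green potential. Then $p(y)\le H(y)=\overline X(y,4r)$, and $|\nabla H|\le CH(y)/r$ in $B(y,2r)$. The Green function $G_0$ of the ball satisfies
\[
\int_{B(y,2r)}|\nabla_zG_0(z,\zeta)|\,|z-y|^{1-n}dz\le CG_0(y,\zeta).
\]
This follows from the Riesz composition formula if $\zeta\in B(y,3r)$, and from Harnack's inequality otherwise. Integrating against $\Delta X$ gives the claim.

For (iii), use the same decomposition in $B(y,r)$. By Harnack's inequality $p\ge\e_n\overline X(y,r)$ on $E$ if $\e_n$ is small, while $\int p\le Cr^2\Delta X(B(y,r))$.
\end{proof}

\begin{lemma}\label{weak}
Let $\mu$ be a finite measure. Suppose that each point $y$ of a set $A$ has a radius $r<|y-o|/2$ with $\mu(B(y,r))>\lambda F_G(y,r)$, and that these radii are bounded. Then the lines meeting $A$ have outer measure at most $C\|\mu\|/\lambda$.
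\end{lemma}

\begin{proof}
A line meeting $B(y,r)$ has length at least $r$ in $B(y,2r)$. By \eqref{flux} such lines have measure at most $F_G(y,r)$. Now apply the Besicovitch covering theorem.
\end{proof}

\begin{lemma}\label{diff}
Let $\nu$ be a finite measure and $q=d\nu/d\omega$. For almost every line with a finite endpoint $\xi$,
\[
|\nu-q(\xi)\omega|(B(y,r))=o(F_G(y,r))\quad\text{as $y\to\xi$ along the line and $r\to0$.}
\]
\end{lemma}

\begin{proof}
Write $\nu=\psi\omega+\nu'+\nu''$, where $\psi$ is continuous, $\|q-\psi\|_{L^1(\omega)}+\|\nu'\|<\e$, and $\nu''$ is supported by a compact $\omega$-null set. If $\xi$ is outside this set, then by Lemma \ref{sub}(ii) the upper limit of the ratio of the two sides is at most
\[
C|\psi(\xi)-q(\xi)|+\limsup|\nu'|(B(y,r))/F_G(y,r).
\]
By Chebyshev's inequality and Lemma \ref{weak}, this exceeds $\lambda$ on a set of lines of measure at most $C\e/\lambda$. Let $\e\to0$.
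\end{proof}

\section{Proof of Theorem \ref{A}}\label{S3}

Fix $x\ne o$. The main task is to show that $K(x,\cdot)$ has a limit along almost every line. By the maximum principle this function is bounded outside a compact neighborhood $\Sigma\subset\Omega$ of $\{o,x\}$.

\subsection{Lines tending to infinity}
Let $\Gamma$ be the Newtonian kernel and $p(z)=1-\|\omega^z\|$. We may assume $p(o)>0$, since otherwise these lines form a null set. For $z=o,x$ we have
\[
G(z,y)=\Gamma(y-z)-\int\Gamma(y-\xi)\,d\omega^z(\xi).
\]
By dominated convergence, the integral over $|\xi-y|\ge|y|/8$ equals $(1-p(z)+o(1))\Gamma(y)$ as $y\to\infty$.

Apply Lemma \ref{weak} in each dyadic shell, with $\mu$ the restriction of $\omega$ to a slightly larger shell. By the Borel--Cantelli lemma, along almost every line tending to infinity,
\[
\sup_{s\le|y|/8}\omega(B(y,s))/F_G(y,s)\to0 .
\]
Since $\omega^x\le C\omega$ and $G\le\Gamma(\cdot-o)$, Lemma \ref{sub}(ii) shows that the integral over $|\xi-y|<|y|/8$ is $o(\Gamma(y))$. Hence $K(x,y)\to p(x)/p(o)$.

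\subsection{Passages}
Suppose that $K(x,\cdot)$ has no limit along a line with a finite endpoint $\xi$. Let $k=d\omega^x/d\omega$. Choose a rational $c_0\ne k(\xi)$ strictly between the lower and upper limits, and a small rational $\delta$ with the sign of $c_0-k(\xi)$. Put
\[
w=(G(x,\cdot)-c_0G)/\delta,\qquad h=w/G .
\]
Then $\liminf h<0$ and $\limsup h>5$ along the line, and the density of $\Delta w$ with respect to $\omega$ is negative at $\xi$. There are countably many choices, so we fix $w$. We also fix a ball containing $\xi$.

Outside $\Sigma$ we have $|h|\le M$ and $|\Delta w|\le M\omega$ for some $M$. The functions
\[
U=(-w)^+,\qquad V_c=(w-cG)^+\quad(c\ge0)
\]
are subharmonic in $\R^n\setminus\Sigma$ and are at most $MG$. We restrict all Riesz measures to a compact neighborhood, disjoint from $\Sigma$, of the part of $\partial\Omega$ in the fixed ball. They are then finite. Only small balls inside this neighborhood will occur.

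Since $\Delta U\ge-\Delta w$, it suffices to prove that the following \emph{bad} lines form a null set: those which end in the fixed ball, satisfy $\liminf h<0$ and $\limsup h>5$, and have
\[
q:=\frac{d\Delta U}{d\omega}(\xi)>0 .
\]
By Lemmas \ref{diff} and \ref{sub}, on almost every bad line, as $y\to\xi$ and $r\to0$,
\begin{equation}\label{D}
\begin{aligned}
|\Delta U-q\omega|(B(y,r))&=o\big(r^{n-2}\overline G(y,4r)\big),\\
\overline U(y,r)-U(y)&=q\big(\overline G(y,r)-G(y)\big)+o\big(\overline G(y,4r)\big).
\end{aligned}
\end{equation}
Also, as for any Radon measure, at $\omega$-almost every $\xi$,
\begin{equation}\label{dens}
\liminf_{s\to0}s^{-n}\omega(B(\xi,s))>0 .
\end{equation}

A \emph{passage} is an arc $\gamma$ of a line which starts with $h=1$, ends with $h=5$, and has $1<h<5$ in between. A bad line contains infinitely many passages. They do not overlap and they shrink to $\xi$. For $c=0$ and $c=3$ choose a subarc $\gamma_c\subset\gamma$, from $z_c$ to $y_c$, on which $h$ goes from $c+1$ to $c+2$ and stays in $[c+1,c+2]$.

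The function $Gh^2$ is subharmonic across $\partial\Omega$, and its Laplacian in $\Omega\setminus\Sigma$ is $2G|\nabla h|^2$. Apply \eqref{flux} to $\varphi=G|\nabla h|^2/|\nabla G|$ near the boundary. It shows that $\int_0^{t_0}t\,|\frac d{dt}h(\ell(t))|^2dt<\infty$ for almost every bad line and some $t_0>0$. By the Cauchy--Schwarz inequality,
\[
G(z_c)/G(y_c)\to\infty
\]
along the passages of such a line. From now on we consider only short passages for which both ratios exceed a large dimensional constant.

Put $T_c=V_c+V_{c+2}$. Then $T_c(y_c)=2G(y_c)$ and $T_c(z_c)=G(z_c)$. By Lemma \ref{sub}(i) there is a radius $R_c\le2\diam\gamma$ such that
\begin{equation}\label{R}
\overline{T_c}(y_c,R_c)=T_c(y_c)+\tfrac14G(y_c).
\end{equation}
When $c$ is fixed we write $y,R$ for $y_c,R_c$. By the same lemma,
\begin{equation}\label{exit}
V_c\le CG(y)\ \text{ in }B(y,R/2),\qquad z_c\notin B(y,R/2).
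\end{equation}

Consider $Z=V_{c+1}-2V_{c+2}+V_{c+3}=G\,(1-|h-c-2|)^+$. Spherical means of subharmonic functions increase, so \eqref{R} gives $\overline Z(y,r)\ge G(y)/2$ for all $r\le R$. On $\{Z>0\}$ we have $Z\le G\le V_c$. Therefore the set $E=\{Z>0\}\cap B(y,R/2)$ satisfies
\begin{equation}\label{E}
|E|\ge R^n/C,\qquad c+1<h<c+3\ \text{ and }\ G\le CG(y)\ \text{ on }E .
\end{equation}

\subsection{Hellinger sums}
Fix finitely many shifted dyadic grids such that every ball lies in a cube of comparable size from one of them. Let $s(Q)$ be the side of a cube $Q$. For $V=V_0$ or $V_3$ put $\nu=\Delta V$, $\mu=\omega+\nu$, and
\[
\mathcal D_V(Q)=\sum_{m\ge1}2^{-m}\Big(\sqrt{\mu(Q)\nu(Q)}-\sum_{Q'}\sqrt{\mu(Q')\nu(Q')}\Big),
\]
where $Q'$ runs over the descendants of $Q$ of generation $m$. The bracket equals
\begin{equation}\label{hel}
\frac12\sqrt{\mu(Q)\nu(Q)}\sum_{Q'}\Big(\sqrt{\mu(Q')/\mu(Q)}-\sqrt{\nu(Q')/\nu(Q)}\Big)^2\ge0 .
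\end{equation}
Its sum over a grid telescopes and is at most $m\sqrt{\|\mu\|\|\nu\|}$. Hence $\mathcal D=\mathcal D_{V_0}+\mathcal D_{V_3}$ satisfies $\sum_Q\mathcal D(Q)<\infty$.

\begin{lemma}\label{paid}
Let $c\in\{0,3\}$. Along the passages of almost every bad line,
\[
\sup_{Q\ni y,\ s(Q)\ge R}\ \frac{\mathcal D(Q)}{G(y)R^{n-2}(s(Q)/R)^{n+1}}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
We show that the passages for which the ratio exceeds $\e$ for some $Q$ form a sparse family. Let $Q'\subset Q$ be the cube of the same grid which contains $y$ and has diameter $d\in(R/100,R/50]$. Let $x'$ be its center, and let $\varphi_{Q'}$ be $1/d$ times the indicator of $B(x',2d)\cap\{h\ge c+1\}$. By \eqref{exit}, $\int_\gamma\varphi_{Q'}\,ds\ge1$.

On $\{h\ge c+1\}$ we have $G=V_c-V_{c+1}$. So Lemma \ref{sub}(ii) and \eqref{exit} give
\[
\int\varphi_{Q'}|\nabla G|\le CR^{n-2}G(y)\le C\e^{-1}\mathcal D(Q)\big(s(Q')/s(Q)\big)^{n+1}.
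\]
A cube has $2^{nm}$ descendants of generation $m$. Hence the sum over all pairs $(Q,Q')$ that occur is finite.
\end{proof}

Call a bad line \emph{typical} if it has all the properties established so far for almost every bad line. The next lemma is the heart of the proof. Note that $U=0$ on $E$ and at $y$.

\begin{lemma}\label{gap}
Fix $c\in\{0,3\}$, $V\in\{V_0,V_3\}$, $L\ge1$ and $\e>0$, and put $\rho=LR$. A typical line has no infinite sequence of passages along which
\[
\overline G(y,\rho)\ge(1+\e)G(y),\qquad \overline V(y,\rho)\ge\e G(y),\qquad \sup_EV=o\big(\overline V(y,\rho)\big).
\]
\end{lemma}

\begin{proof}
Suppose there is such a sequence. We pass to subsequences freely, and constants may depend on the sequence. Put $Y=G+V$, so that $G\le Y\le(M+1)G$. Let $\Lambda$ be a large dimensional constant.

\emph{Choice of scale.} Let $r=\Lambda^j\rho$, where $j\ge0$ is the least integer such that
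\begin{equation}\label{doub}
\overline X(y,\Lambda r)\le\Lambda^{7/2}\,\overline X(y,r)\quad\text{for $X=Y$ or for $X=V$.}
\end{equation}
This radius exists and tends to zero. Otherwise we would have $\overline Y(y,s)\le Cs^{7/2}$ for $\rho\le s\le r_0$, with a fixed $r_0>0$. Letting $y\to\xi$ would give $\omega(B(\xi,s))\le Cs^{n+3/2}$ for small $s$, contrary to \eqref{dens}. We may assume that \eqref{doub} holds with the same $X$ along the sequence.

Choose a grid cube $Q$ with $B(y,\Lambda'r)\subset Q\subset B(y,\Lambda r/2)$, where $\Lambda'=\Lambda/C_n$. Rescale so that $y=0$ and $r=1$. We write $B_s=B(0,s)$ and omit the center from spherical means. Put $a=\Delta Y(Q)$ and $b=\Delta V(Q)$, so that $a\ge b$.

\emph{The measures are not degenerate.} We claim that
\begin{equation}\label{nd}
\overline V(1)\le C\Delta V(B_1),\qquad \overline X(1)\le C\Delta X(B_1).
\end{equation}
If $j\ge1$, then the means of both $V$ and $Y$ at least double between the radii $1/\Lambda$ and $1$, and Lemma \ref{sub}(i) applies. If $j=0$, the first inequality follows from Lemma \ref{sub}(iii) and \eqref{E}. There remains the case $j=0$, $X=Y$. Then $\overline G(4)\le C\overline G(1)$, so \eqref{D} gives $\overline U(1)\ge\overline G(1)/C$. Since $U=0$ on $E$, Lemma \ref{sub}(iii) gives $\Delta U(B_1)\ge\overline G(1)/C$. By \eqref{D} the same bound holds for $\omega(B_1)$. This proves \eqref{nd}.

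\emph{The measures are asymptotically proportional.} In the original coordinates, \eqref{nd} and the minimality of $j$ give
\[
b\ge C^{-1}r^{n-2}(r/\rho)^{7/2}\,\overline V(y,\rho)\ge C^{-1}G(y)R^{n-2}(r/R)^{n+3/2}.
\]
By Lemma \ref{paid}, $\mathcal D(Q)=o(b)=o(\sqrt{ab})$. By \eqref{hel}, the rescaled probability measures $a^{-1}\Delta Y|_Q$ and $b^{-1}\Delta V|_Q$ converge weakly to the same measure $\pi$. By \eqref{doub} and \eqref{nd} we have $\Delta X(Q)\le C\Delta X(B_1)$. Hence $\pi(\overline B_1)>0$.

\emph{The limit.} It follows that $a\le C\Delta Y(B_2)\le C\overline Y(4)$. By Lemma \ref{sub}(i),
\[
\overline Y(\Lambda')\le\overline Y(1)+Ca\le C\overline Y(4),\qquad \overline V(\Lambda')\le\overline V(1)+Cb\le Cb .
\]
Therefore $Y/\overline Y(4)$, $U/\overline Y(4)$ and $V/b$ are bounded in $B_{\Lambda'/2}$. They converge in $L^1_{loc}$ to subharmonic functions $Y_*,U_*,V_*$ with $U_*V_*=0$ almost everywhere. We have $\Delta V_*=\pi$ and $\Delta Y_*=\lambda'\pi$. Since $\omega=\Delta Y-\Delta V$, we also have $\omega/\overline Y(4)\to\lambda\pi$, where $0\le\lambda\le\lambda'<\infty$.

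The first formula in \eqref{D} gives $\Delta U_*=q\lambda\pi$ in $B_{\Lambda'/4}$. The second, at radius $4$, gives $\overline{U_*}(4)>0$. If $\lambda=0$, then $U_*$ is a positive harmonic function in $B_{\Lambda'/4}$, so $V_*=0$ there and $\pi(\overline B_1)=0$. Hence $\lambda>0$. The function $H=U_*-q\lambda V_*$ is harmonic in $B_{\Lambda'/4}$, and
\[
|H|=U_*+q\lambda V_*\not\equiv0 .
\]

Suppose that $j$ stays bounded. The rescaled sets $E$ then have measure bounded below. On them $U=0$ and $V/b\to0$, so $\int_E|H|\to0$. This is impossible, since the zero set of $H$ has measure zero.

Suppose that $j\to\infty$. By the minimality of $j$, the means of $Y_*$, $V_*$ and $|H|$ at radius $\Lambda^{-i}$ are $O(\Lambda^{-7i/2})$ as $i\to\infty$. So these three functions vanish at the origin, and $H$ vanishes there to order at least four. The Schwarz lemma for harmonic functions gives
\[
\overline{|H|}(\Lambda'/8)\ge\kappa_n\Lambda^4\,\overline{|H|}(1)>0,
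\]
with $\kappa_n>0$ depending only on $n$. The Riesz measures of the three functions are positive multiples of $\pi$. By Lemma \ref{sub}(i) their spherical means are proportional, so the last inequality holds for $Y_*$ and $V_*$ too. This contradicts \eqref{doub} if $\kappa_n\Lambda^{1/2}>1$.
\end{proof}

\begin{lemma}\label{reg}
Along the passages of a typical line,
\[
\overline{T_0}(y_c,50R_c)=O(G(y_c))\quad(c=0,3),\qquad \overline{T_3}(y_0,50R_0)=o(G(y_0)).
\]
\end{lemma}

\begin{proof}
Note that $T_c\le2V_c$. Suppose that $\overline{V_0}(y,50R)/G(y)\to\infty$ along a subsequence. We have $G\ge V_0/M$, and $V_0\le CG(y)$ on $E$ by \eqref{E}. This contradicts Lemma \ref{gap} with $V=V_0$.

Now let $c=0$ and suppose that $\overline{V_3}(y,50R)\ge\e G(y)$ along a subsequence. Since $V_3=0$ on $E$, Lemma \ref{gap} forces $\overline G(y,LR)/G(y)\to1$ for every $L\ge50$. Rescale by $R$ and divide by $G(y)$. Then $G$ converges in $L^1_{loc}(\R^n)$ to a positive harmonic function, hence to $1$. Since $|w|\le MG$ and $|\Delta w|\le M\omega$, the function $w$ converges to a bounded harmonic function, hence to $h(y)=2$. So $V_3$ converges to zero, a contradiction.
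\end{proof}

\subsection{End of the proof}
Put $\tau=\Delta T_0$ and $\sigma=\Delta T_3$. For $B=B(y,s)$ put
\[
\Phi(B)=F_{V_0}(y,5s)+F_{V_1}(y,5s)+\tau(50B).
\]
Integrate over $0<s<R_c$ against $s^{1-n}ds$, with center $y_c$. By Lemmas \ref{sub} and \ref{reg}, the integral of $\Phi(B)$ is $O(G(y_c))$ for both values of $c$, and the integral of $\sigma(50B)$ is $o(G(y_0))$ for $c=0$. By \eqref{R}, the integral of $\tau(B)$ for $c=0$ and that of $\sigma(B)$ for $c=3$ are fixed multiples of $G(y_c)$.

Hence each typical line has an integer $A$ with the following property. All but finitely many of its passages $\gamma$ have a \emph{high} ball $B^+$ and a \emph{low} ball $B^-$, centered on $\gamma$ and of radii at most $2\diam\gamma$, such that
\begin{equation}\label{hl}
\Phi(B^+)<A\sigma(B^+),\qquad \Phi(B^-)+2A^2\sigma(50B^-)<A\tau(B^-).
\end{equation}
We show that for fixed $A$ the passages having such balls form a sparse family. This will prove that the bad lines form a null set.

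By Vitali's lemma, select disjoint high balls and assign each passage to a selected ball $B$ with $B^+\subset5B$. These balls form the first generation. If the passage leaves $10B$, we \emph{charge} it to $B$. Otherwise it lies in $10B$, so both its balls lie in $50B$. For each $B$, repeat the selection with the low balls of the passages assigned to $B$ and not charged. This gives the second generation. Continue in this way, alternating high and low balls.

Let $S_i$ be the sum over generation $i$ of $\sigma(B)$ if $i$ is odd, and of $\tau(B)$ if $i$ is even. The children of $B$ are disjoint and lie in $50B$. So \eqref{hl} gives
\[
S_1\le\|\sigma\|,\qquad S_{2i}\le AS_{2i-1},\qquad S_{2i+1}\le S_{2i}/(2A).
\]
Thus $\sum S_i<\infty$. Every passage is eventually charged. Otherwise its high ball would lie in $50B$ for some ball $B$ of each even generation, and then $0<\sigma(B^+)\le S_{2i}/(2A)\to0$.

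For a selected ball $B$ of radius $s$, let $\varphi_B$ be $1/(5s)$ times the indicator of $10B\cap\{h\ge1\}$. A passage charged to $B$ has $\int_\gamma\varphi_B\,ds\ge1$. Since $G=V_0-V_1$ on $\{h\ge1\}$,
\[
\sum_B\int\varphi_B|\nabla G|\le\sum_B\Phi(B)\le A\sum_iS_i<\infty .
\]
So the family is sparse, and $K(x,\cdot)$ converges along almost every line.

Apply this to a countable dense set of points $x$. By Harnack's inequality, almost every line converges in $\widehat\Omega$. Let $W_t$ be the point at which Brownian motion from $o$ first meets $\{G=t\}$. It has the same distribution as $\ell(t)$. As $t\to0$, it converges almost surely to a minimal Martin point with distribution $\mu_1$ \cite{D}. Hence $\zeta(\ell)$ has distribution $\mu_1$, and Theorem \ref{A} is proved. \qed

\section{Proof of Theorem \ref{B}}\label{S4}

We first allow auxiliary sources on the boundary. With their help it is easy to move the lines up and down through the values of $u$. Then we remove the sources, one value at a time.

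\subsection{Systems}
A \emph{box set} is the interior $D$ of a finite union of closed boxes with sides parallel to the axes, such that $\R^n\setminus\overline D$ is connected. A \emph{system} consists of a box set $D$, a step function $f$ on $\partial D$, and finitely many \emph{poles} $\zeta_i\in\partial D$ with weights $a_i>0$, at least one on each component of $D$. Near each pole the boundary must be flat and $f$ must be constant. The value $f(\zeta_i)$ is the \emph{type} of the pole.

A boundary point is \emph{ordinary} if it is not a pole and, near it, the boundary is flat and $f$ is constant. A \emph{patch} is a finite union of closed $(n-1)$-dimensional boxes of ordinary points.

In this section $G=\sum a_i\mathcal P_D(\cdot,\zeta_i)$, where $\mathcal P_D$ is the Poisson kernel. The \emph{flux} is the measure $\omega=\partial_nG\,dS$, where $\partial_n$ is the inner normal derivative. It is infinite near each pole. The \emph{lines} are the trajectories of $-\nabla G$. By Hopf's lemma each ordinary point is the end of exactly one line. The flux of a bundle of lines is the same through all its cross-sections.

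Let $u_\varphi$ solve the Dirichlet problem with data $\varphi(f)$, and put $u=u_{\rm id}$. Let $\omega_c$ be the part of $\omega$ that comes from the poles of type $c$. By the symmetry of the Green function,
\[
\beta_c(\varphi):=\sum_{f(\zeta_i)=c}a_i\,\partial_nu_\varphi(\zeta_i)=\int\big(\varphi(f)-\varphi(c)\big)\,d\omega_c .
\]
We regard $\beta_c$ as a signed measure on the values of $f$. The \emph{balance} and the \emph{drift} of the system are
\[
\beta=\sum_c\beta_c,\qquad d=\sum_c|\beta_c({\rm id})| .
\]
If there is no pole of type $c$, then $\beta(\{c\})=\omega(f=c)$.

We also allow a connected $D$ with a single interior pole $o$ in place of the boundary poles. Then $G$ is the Green function, $\omega$ is harmonic measure, and we put $\beta(\varphi)=u_\varphi(o)$.

A patch $E$ is \emph{$\theta$-marked} if every line ending in $E$ passes through a point where $u>\theta$. These points can be taken in a compact subset of $D$. Marking is stable in the following sense. Suppose that the system is changed away from $E$, that $G$ changes little enough on compact sets and near $E$, and that $u$ changes by less than $\e$ at and near those points. Then $E$ is $(\theta-\e)$-marked and its flux changes as little as we please. Indeed, the lines traced backwards from $E$ depend continuously on $\nabla G$.

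\subsection{Two operations}
Fix an integer $m$ and put $\Delta_c=\delta_{c+1/m}+\delta_{c-1/m}-2\delta_c$. The first operation moves a bundle of lines one step up or down, as we choose.

\begin{lemma}\label{step}
Let $P$ be a patch on which $f=c$, and choose a sign. There is a sequence of systems on the same set $D$, obtained by adding poles of type $c$ and changing $f$ on $P$, with the following properties. Each has a patch $E\subset P$ on which $f=c\pm1/m$. The flux of $E$ tends to $\omega(P)$, the balance tends to $\beta+\omega(P)\Delta_c$, and the drift tends to $d$. If $P$ is $\theta$-marked, then so is $E$.
\end{lemma}

\begin{proof}
Let $P'$ be a patch in the interior of $P$ with $|P\setminus P'|$ small, and let $\Lambda$ be large. Put poles of weight $\Lambda\delta^n$ at the points of a lattice of mesh $\delta$ in $P'$. Let $G^*$ be the function they add to $G$. Its flux density on $P'$ is at least $\Lambda/C$. The total new weight is $O(\Lambda\delta)$. So as $\delta\to0$ we have $G^*\to0$ in $C^1$ away from $P'$, up to the flat boundary.

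Consider the tube formed by the old lines ending in $P$, below a small level $G=t$. The new flux through its top tends to $\omega(P)$, and the total absolute flux through its side tends to zero. No line approaches a pole, since $G+G^*$ decreases radially near it. As for Green lines, those that run into critical points carry no flux. Hence the new lines which enter through the top and stay in the tube end in an open set $E_0\subset P$ whose flux tends to $\omega(P)$. The density bound gives
\[
|E_0|\le C/\Lambda+|P\setminus P'| .
\]
So nearly all the flux of $E_0$ comes from the new poles.

Take a patch $E_1\subset E_0$ carrying nearly all this flux, and set $f=c\pm1/m$ on it. In a tiny punctured neighborhood of a new pole choose another patch with the same $G^*$-flux, and set $f=c\mp1/m$ there. The new poles then contribute nothing to the drift, and nearly $\omega(P)\Delta_c$ to the balance. We have changed $f$ only on a set of small area. So the contributions of the old poles change little, and $u$ changes little on compact sets.

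Let $E$ be a slightly smaller patch inside $E_1$. Traced backwards, the lines ending in $E$ reach the top of the tube and then stay close to old lines ending in $P$. So the marking persists. Finally let $\delta\to0$, $\Lambda\to\infty$ and $|P\setminus P'|\to0$, in this order.
\end{proof}

The second operation feeds the poles of type $c$ of one system from the boundary of another. It is essential that the number $\eta$ below does not depend on the system that supplies the flux.

\begin{lemma}\label{attach}
Let $\mathcal S'$ be a system with boundary poles and a $\theta$-marked patch $E'$, and denote its data by primes. Let $c$ be a type and $\e>0$. There is $\eta\in(0,\e)$ with the following property.

Let $\mathcal S$ be any system, let $P$ be a patch on which $f=c$, and put $\phi=\omega(P)>0$. Then one can enlarge $D$ arbitrarily near $P$, adding only poles whose types occur in $\mathcal S'$ and differ from $c$, so that:
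\begin{enumerate}[(i)]
\item $G$ changes arbitrarily little in $D$, and $u$ changes by less than $\eta(d'+\e)$ on any prescribed compact subset of $D$;
\item the new balance is within $\e\eta\phi$ of $\beta+\eta\phi\beta'$; if $\mathcal S$ has boundary poles, the new drift is less than $d+\eta\phi(d'+\e)$;
\item the added part contains a $\theta$-marked patch of flux greater than $\eta\phi(\omega'(E')-\e)$. On it $f$ takes the same values as on $E'$, and the points where its lines have $u>\theta$ lie in the added part.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A periodic model.} Dilate $\mathcal S'$, adjusting the weights so that fluxes are unchanged, and place it inside $(0,1)^{n-1}\times(-1,0)$. Join each pole $\zeta_i$ of type $c$ to the half-space $\{x_n>0\}$ by a polygonal tube of width $s_i\le s_0$ in the same cube. The exterior of $D'$ is connected and $n\ge3$, so the tubes can be made disjoint, and the exterior stays connected. Repeat this periodically, and call the resulting open set $W$. Put $f=c$ on the boundary of the tubes and of the half-space.

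Let $\Psi$ be the harmonic function in $W$ which vanishes on $\partial W$ and has $\Psi-x_n$ bounded. Let $A_i$ be its integral over the opening $O_i$ of the $i$-th tube into $D'$. Then in $D'$
\[
\Psi=\sum_i\int_{O_i}\mathcal P_{D'}(\cdot,\zeta)\Psi(\zeta)\,dS(\zeta).
\]
The function $A_i$ is continuous in the widths and vanishes when $s_i=0$. Since $\Psi$ increases with the domain, $A_i$ is bounded below when $s_i=s_0$. By the Poincar\'e--Miranda theorem, for all small $\eta$ we can choose the widths so that $A_i=\eta a_i$ for every $i$.

Let $G^W$ be the periodic function in $W$ generated by the remaining poles, bounded at infinity. Let $u^W_\varphi$ be the bounded solution of the Dirichlet problem in $W$ with data $\varphi(f)$. As $s_0\to0$ the openings shrink to points. Hence
\begin{equation}\label{model}
\eta^{-1}\Psi+G^W\to G',\qquad u^W_\varphi\to u'_\varphi
\end{equation}
in $D'$. By reflection, the gradients converge too, up to the ordinary boundary points, and $\partial_nu_\varphi^W$ converges at the remaining poles. As $x_n\to\infty$, the function $u_\varphi^W$ tends to a constant $\varphi(c)+b(\varphi)$. Green's formula over one period gives
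\begin{equation}\label{b}
b(\varphi)=\int\big(\varphi(f)-\varphi(c)\big)\partial_n\Psi\,dS=\sum_i\int_{O_i}\Psi\,\partial_nu'_\varphi\,dS=\eta\big(\beta'_c(\varphi)+o(1)\big).
\end{equation}
We fix $s_0$ and $\eta$ so that the errors in \eqref{model} and \eqref{b} are small enough in terms of $\e$ and $\mathcal S'$, and so that $E'$ is $\theta$-marked in the model.

\emph{Transplanting the model.} Fill $P$, up to a thin margin, with a grid of cells of side $\delta$. Behind each cell attach one period of the model, dilated by $\delta$. Normalize the weights of its poles so that their fluxes are those of $\mathcal S'$ multiplied by $\eta\,\omega(\text{cell})$. Denote the new functions by $G_\delta$ and $u_{\varphi,\delta}$.

We claim that $0\le G_\delta-G\le C\delta$ in $D$. Let $N$ be the supremum of $G_\delta$ over the openings in $P$. The maximum principle gives $0\le G_\delta-G\le N$ in $D$. Around a point $z$ of an opening take the part of $D$ in a box of side $L\delta$ made of whole cells, together with the pieces attached to these cells. For large fixed $L$, the harmonic measure at $z$ of the boundary of this set inside $D$ is at most $1/2$. On that boundary $G_\delta\le N+CL\delta$. The poles of the set contribute $O(\delta)$ at $z$. Hence $N\le N/2+C\delta$, which proves the claim.

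Now blow up by $1/\delta$ at cells tending to an interior point $\zeta$ of $P$. A bounded harmonic function in $W$ with zero boundary values vanishes. By this uniqueness and the claim,
\[
G_\delta/(\delta\,\partial_nG(\zeta))\to\Psi+\eta G^W,\qquad u_{\varphi,\delta}\to u_\varphi^W .
\]
The convergence is uniform for $\zeta$ in compact subsets of the interior of $P$. Together with \eqref{model} and the stability of marking, this gives (iii).

It also shows that $u_{\varphi,\delta}$ is close to $\varphi(c)+b(\varphi)$ at height $L\delta$ above such compact subsets, when $L$ is large. By the maximum principle, in the original coordinates,
\[
u_{\varphi,\delta}\to u_\varphi+b(\varphi)\,{\rm hm}(\cdot,P)\quad\text{in }D,
\]
where ${\rm hm}$ is the harmonic measure of $D$. With \eqref{b} this gives (i).

Finally, the contribution of the old poles to $\beta(\varphi)$ changes in the limit by $b(\varphi)\phi$, and their contribution to the drift by at most $|b({\rm id})|\phi$. The new poles of each type $c'\ne c$ contribute $\eta\phi\beta'_{c'}$, up to the error in \eqref{model}. The cells near $\partial P$ are negligible here, because the rescaled normal derivatives at their poles are bounded. This gives (ii).
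\end{proof}

\subsection{Removing the sources}
Put $\beta_*=\frac2m(\delta_2+\delta_{-2}-2\delta_0)$.

\begin{lemma}\label{machine}
For every $\e>0$ there is a system with $|f|\le2$, all of whose poles have type $0$, such that
\begin{equation}\label{star}
\|\beta-\beta_*\|<\e,\quad d<\e,\quad\text{and $\{f=0\}$ contains a $(1-\e)$-marked patch of flux $>1-\e$.}
\end{equation}
\end{lemma}

\begin{proof}
All values of $f$ will be multiples of $1/m$ in $[-2,2]$. We first obtain \eqref{star} with poles of all types in $(-2,2)$.

Start with a cube with $f=0$, one pole, and a patch of flux $1$. Apply Lemma \ref{step} $m$ times upwards, each time to the patch just produced. The last patch has $f=1$, so it is $(1-\e)$-marked. Then apply the lemma $m$ times downwards. We obtain the required marked patch, an arbitrarily small drift, and a balance close to $\sum t_c\Delta_c$. Here $0\le t_c\le2$ for $c\in[0,1]$, and $t_c=0$ otherwise.

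We can add any positive multiple of $\Delta_c$ to the balance without changing the drift. To do so, adjoin a separate cube with one pole of type $c$, on which $f=c$ except on two patches of equal flux where $f=c\pm1/m$. Since $2(2-|c|)\ge t_c$ and
\[
\sum_{|c|<2}2(2-|c|)\Delta_c=\beta_* ,
\]
we arrive at \eqref{star}.

Now suppose that \eqref{star} can be achieved, for every $\e$, with poles of types in a set $S\ni0$. Let $c\in S\setminus\{0\}$. We show that type $c$ can be dispensed with. Fix a large $T$, and let $\mathcal S'$ satisfy \eqref{star} with $\e$ much smaller than $1/T$. Take $\eta$ from Lemma \ref{attach}.

Start with a cube with one pole of type $0$, on which $f=0$ except on two patches of flux $1$ where $f=\pm c$. Apply Lemma \ref{attach} $N=\lceil2T/\eta\rceil$ times, each time to a patch of flux $1/2$ in the current set $\{f=c\}$. Such a patch always exists. Indeed, there are no poles of type $c$, so the flux of $\{f=c\}$ equals $\beta(\{c\})$. It starts at $1$. Since $\beta_*(\{c\})=0$, it changes by at most $\e\eta$ at each step, and $N\e\eta<1/2$.

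The marked patches lie in $\{f=0\}$, so later steps do not touch them. By part (i) of the lemma their level drops by at most $2N\eta\e\le CT\e$ in all. At the end
\[
\|\beta-T\beta_*\|\le C+CT\e,\qquad d\le CT\e,
\]
and $\{f=0\}$ contains a $(1-CT\e)$-marked patch of flux at least $T(1-C\e)$. Divide all weights by $T$. Since $1/T$ and $T\e$ are as small as we please, we obtain \eqref{star} with types in $S\setminus\{c\}$. After finitely many such steps only type $0$ is left.
\end{proof}

\subsection{The domain}

\begin{lemma}\label{stage}
Let $D$ be a connected box set with an interior pole $o$, and let $f$ take values in $(-1,1)$. Let $\e_0>0$. One can enlarge $D$ within distance $\e_0$, adding no poles and keeping $f$ in $(-1,1)$, so that the following holds. The balance changes by less than $\e_0$, and so do $G$ and $u$ on any prescribed compact subset of $D$. Outside a set of Green measure $\e_0$, every line has two points $y,y'$ in the added part with
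\begin{equation}\label{osc}
u(y)-u(y')>\tfrac1{10}\big(1-|u(y')|\big).
\end{equation}
\end{lemma}

\begin{proof}
We treat the finitely many values $c$ of the original $f$ in turn. Put $\lambda=(1-|c|)/4$. Take the system of Lemma \ref{machine} and replace each of its values $v$ by $c+\lambda v$. This gives a system $\mathcal S'$ with values in $(-1,1)$, all of whose poles have type $c$. Take $\eta$ from Lemma \ref{attach}, and fix a small $\phi>0$.

As long as the part of $\{f=c\}$ outside the marked patches created so far has flux greater than $\phi$, apply Lemma \ref{attach} to a patch of flux $\phi$ in that part. No poles are added, and the set stays connected. Each step increases the marked flux by at least $\eta\phi/2$. The total flux is $1$, so there are at most $2/(\eta\phi)$ steps. Altogether $\beta$ changes by at most $C(1/m+\e)$, and $u$ changes on the relevant compact sets by at most $C\e/\phi$.

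Choose $\phi$, $1/m$ and $\e/\phi$ small enough in terms of $\e_0$ and the original values of $f$. When all the values have been treated, the marked patches have total flux greater than $1-\e_0$. A line ending in a patch marked for the value $c$ passes through a point $y$ of the added part with $u(y)>c+\lambda/2$. Near its end, $u$ tends to $c$. Since $\lambda/2=(1-|c|)/8$, we get \eqref{osc}.
\end{proof}

Start with a cube $D_0$ and $f_0=0$, and apply Lemma \ref{stage} repeatedly, with $\e_0\le2^{-k}$ at step $k$. We obtain increasing domains $D_k$ with data $G_k,u_k,\beta_k$. Their union $\Omega$ is bounded, and $G_k$ increases to its Green function.

After step $k$, fix a compact family of initial arcs of Green lines, of measure at least $1-2^{1-k}$, which contain points outside $D_{k-1}$ satisfying \eqref{osc}. We make all later changes so small on compact sets that two things hold. First, $u_k$ converges locally uniformly to a harmonic function $u$ with $|u|\le1$. Second, the Green lines of $\Omega$ with the same initial directions as these arcs still contain points outside $\overline D_{k-1}$ satisfying \eqref{osc} for $u$. This is possible because the lines depend continuously on the Green function.

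By the Borel--Cantelli lemma, almost every line contains such points for all large $k$. If $u$ has a limit along such a line, then \eqref{osc} forces this limit to be $\pm1$.

It remains to exclude these two values. The probability measures $\beta_k$ converge in total variation to a measure $\beta_\infty$ carried by $(-1,1)$. For $p\ge1$ the function $|u_k|^p$ has a harmonic majorant, bounded by $1$, whose value at $o$ is $\int|v|^pd\beta_k(v)$. Passing to the limit gives such a majorant for $|u|^p$. Hence for all $t$
\[
\int|u(\ell(t))|^p\,dg\le\int|v|^p\,d\beta_\infty(v).
\]
By Fatou's lemma, the right-hand side bounds the measure of the lines along which $|u|\to1$. It tends to zero as $p\to\infty$. Theorem \ref{B} is proved. \qed

\section{Application to boundary measures}\label{S5}

\begin{proof}[Proof of Corollary \ref{C}]
Put $\varphi=d\mu_u/d\mu_1$. Let $W_t$ be as at the end of Section \ref{S3}, and let $W_0$ be its limit in $\widehat\Omega$. By the Fatou--Na\"im--Doob theorem \cite{D}, $u(W_t)\to\varphi(W_0)$ almost surely.

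Given $\e>0$, choose a continuous function $\psi$ on $\widehat\Omega$ with $\mu_1(|\psi-\varphi|>\e)<\e$. Since $\ell(t)$ and $W_t$ have the same distribution, for small $t$ we have
\[
g\big(|u(\ell(t))-\psi(\ell(t))|>2\e\big)<2\e .
\]
By Theorem \ref{A}, $\psi(\ell(t))\to\psi(\zeta(\ell))$ almost everywhere, and $|\psi(\zeta(\ell))-\varphi(\zeta(\ell))|\le\e$ outside a set of lines of measure less than $\e$. Since $\e$ is arbitrary, the corollary follows.
\end{proof}

\end{document}
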